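# A note on fourth moments of derivatives of Dirichlet L-functions of bounded conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random matrix theory predicts the fourth moment of $L'(\rho,\chi)$ over the zeros of a fixed Dirichlet $L$-function, and the joint moments $\int|Z|^{4-2h}|Z'|^{2h}$ of its Hardy function for real $h$. Assuming the Generalized Riemann Hypothesis, we prove these predictions as the height tends to infinity, on average over a fixed finite set of characters, up to a relative error that tends to zero as the set grows. The Kuznetsov formula turns the average into a spectral sum. The Eisenstein series produce the random matrix constants, through a sum over partitions. All the cusp forms together weigh no more than a bounded number of moduli.

## 1. Introduction

Let $\chi$ be a primitive character modulo $q$, and let $\rho=\frac12+i\gamma$ run over the zeros of $L(s,\chi)$. Hardy's function $Z_\chi(t)$ is real, with $|Z_\chi(t)|=|L(\frac12+it,\chi)|$. Put $\mathcal L=\log T$. For real $\alpha$ and $0\le h<\frac52$ we study
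$$\mathcal M'_\chi=\sum_{T<\gamma\le2T}|L'(\rho,\chi)|^4,\qquad \mathcal M_\chi(\alpha)=\sum_{T<\gamma\le 2T}|L(\rho+i\alpha/\mathcal L,\chi)|^4,$$
$$\mathcal V_\chi(h)=\int_T^{2T}|Z_\chi(t)|^{4-2h}|Z_\chi'(t)|^{2h}\,dt .$$
For fixed $q$, Rane [Ra] showed that the mean of $\mathcal V_\chi(0)$ over the primitive characters is asymptotic to
$$I_q=\frac{T\mathcal L^4}{2\pi^2}\prod_{p\mid q}\frac{(1-1/p)^3}{1+1/p}.\tag{1}$$
All our constants come from the entire function
$$\Phi_\alpha(u)=\frac{-6}{(2\pi i)^2}\int_{(1)}\int_{(1)}(z_1-z_2)^2\prod_{j=1}^2\exp\Big(z_j+\frac{u}{z_j+i\alpha}\Big)\frac{dz_j}{z_j^4}.\tag{2}$$

**Lemma 1.** *We have $\Phi_\alpha(0)=1$ and*
$$\Phi_0(u)=\sum_{n\ge0}\frac{12\,(2n+4)!\,u^n}{n!\,(n+2)!\,(n+3)!\,(n+4)!}={}_1F_2(\tfrac52;4,5;4u),$$
$$\Phi_\alpha'(0)=2\int_0^1(1-x)(1-x-x^2)e^{-i\alpha x}dx .$$

*Proof.* Let $y(v)=\frac1{2\pi i}\int_{(1)}z^{-4}e^{vz+u/(z+i\alpha)}dz$. Expanding the square in (2) gives $\Phi_\alpha=12(y'^2-yy'')$ at $v=1$. For $\alpha=0$ we have $y=\sum_j u^jv^{j+3}/(j!(j+3)!)$, and we apply Vandermonde's identity
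$$\sum_{i+j=n}\frac1{i!(i+a)!\,j!(j+b)!}=\frac{(2n+a+b)!}{n!(n+a)!(n+b)!(n+a+b)!}.$$
For general $\alpha$ we use $6y=v^3+u\int_0^v(v-x)^3e^{-i\alpha x}dx+O(u^2)$. ∎

The random matrix analogues of these moments are understood. Hughes, Keating and O'Connell [HKO] and Hughes [Hu1, Hu2] computed them in the first cases and stated the conjectures for $\zeta$. Dehaye [De] wrote the integer joint moments as sums over partitions. Real exponents were treated in [AKW, ABGS].

Much less is known about $L$-functions. At the second power, on RH, the discrete moments of $\zeta$ are due to Gonek [Go], and the case $h=\frac12$ to Conrey and Ghosh [CG]. At the fourth power:

- Ng [Ng] found the order of magnitude of $\sum|\zeta'(\rho)|^4$ on RH.
- Conrey [Co] evaluated $\mathcal V(1)$ and $\mathcal V(2)$ for $\zeta$, and bounded $\mathcal V(\frac12)$ from both sides.
- Curran and Heycock [CH] found the order of $\mathcal V(h)$ for $h\le2$.
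- Bettin and Fazzari [BF] evaluated smoothed forms of $\mathcal M(\alpha)$ under a restriction on Fourier support.

Averaging over characters is a standard way to reach higher moments. However, the asymptotic large sieve [CIS] needs conductors that are large compared with the height. Here the conductors stay bounded while the height grows.

By GRH we mean the Riemann Hypothesis for Dirichlet $L$-functions and for the $L$-functions of holomorphic and Maass newforms over $\mathbb Q$ with trivial character. We write
$$\langle F_\chi\rangle=\sum_{Q\le q\le2Q}\frac1{\varphi(q)}\sum_{\chi\bmod q}^{*}F_\chi ,\qquad\text{and}\qquad A\rightsquigarrow c\quad\text{for}\quad\lim_{Q\to\infty}\limsup_{T\to\infty}|A-c|=0 ,$$
where the star restricts the sum to primitive characters.

**Theorem 2.** *Assume GRH. For real $\alpha$ and $0\le h<\frac52$,*
$$\frac{\langle\mathcal M'_\chi\rangle}{\mathcal L^5\langle I_q\rangle}\rightsquigarrow\frac1{1440\,\pi},\tag{3}$$
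$$\frac{\langle\mathcal M_\chi(\alpha)\rangle}{\mathcal L\,\langle I_q\rangle}\rightsquigarrow\frac1{2\pi}\Big(1-4\int_0^1(1-x)(1-x-x^2)\cos\alpha x\,dx\Big),\tag{4}$$
$$\frac{\langle\mathcal V_\chi(h)\rangle}{\mathcal L^{2h}\langle I_q\rangle}\rightsquigarrow\frac{{}_2F_2(\frac52,-2h;4,5;8)}{2^{2h}\cos\pi h}.\tag{5}$$
*At $h=\frac12$ and $h=\frac32$ the right side of (5) is defined by continuity.*

These are the conjectured values. For $q=1$ the normalization in (3) gives the prediction $T\mathcal L^9/(2880\pi^3)$ of [HKO]. For a given accuracy, the theorem involves only finitely many $L$-functions, which do not depend on $T$. It does not reach $\zeta$ itself, or any other single $L$-function.

The proof has three steps.

1. On GRH, $\exp(-uL'/(\mathcal LL))$ is holomorphic to the right of the critical line, and it has a Dirichlet series. So its average against $Z^4$ is a sum of Kloosterman sums. Moving a function of the logarithmic derivative off the line is an idea of [CG] and of Aizenman and Warzel [AW].
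2. We sum over the moduli with the Kuznetsov formula and apply GRH to the forms that appear. Baluyot, Chandee and Li [BCL] do this in another family.
3. We bound the cuspidal part by the method of Soundararajan [So] and Harper [Ha].

The new point is that the cuspidal part is $O(\mathcal L^4)$, with no loss of logarithms and no dependence on $Q$, while the Eisenstein part has size $Q\mathcal L^4$.

Section 2 sets up notation. Section 3 proves the upper bound, and Section 4 treats the Kloosterman sums. Theorem 2 is proved in Section 5. Section 6 discusses the constants, and Section 7 what remains open.

## 2. Definitions

We assume GRH from now on. Fix $\alpha\in\mathbb R$, $U\ge1$, and smooth functions $\Psi,w\ge0$ supported in $[\frac12,3]$. The variable $u$ is complex, with $|u|\le U$. We always take $T$ large in terms of $Q$. Implied constants may depend on $\alpha,U,\Psi,w$ and on any subscripts, but never on $Q$ or $\chi$. The symbol $o(\cdot)$ refers to $T\to\infty$ with $Q$ fixed, uniformly in $u$. We write $s=\sigma+it$, $\sigma_1=\frac12+1/\mathcal L$, and $\hat g(z)=\int_0^\infty g(x)x^{z-1}dx$.

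**Newforms.** The letter $\pi$, used as an index, denotes a newform with trivial character and level dividing a fixed $N$. Its Hecke eigenvalues are $\lambda_\pi(n)$. Its Satake parameters have modulus at most $p^{7/64}$ [KS]. If the form is $L^2$-normalized with first coefficient $\varrho$, we put

- $\kappa_\pi=k$ and $\omega_\pi=\Gamma(k)(4\pi)^{1-k}|\varrho|^2$ for a holomorphic form of weight $k$;
- $\kappa_\pi=|\eta|$ and $\omega_\pi=|\varrho|^2/\cosh\pi\eta$ for a Maass form of eigenvalue $\frac14+\eta^2$.

Then $\sum_{\kappa_\pi\le K}\omega_\pi\ll_NK^2$ for $K\ge1$. For a primitive character $\psi$ and real $\eta$, the Eisenstein eigenvalues are $\lambda_{\psi,\eta}(n)=\sum_{ab=n}\psi(a)\bar\psi(b)(a/b)^{i\eta}$. Their $L$-function is $L(s-i\eta,\psi)L(s+i\eta,\bar\psi)$.

**Logarithmic derivatives.** For any of these $L$-functions put
$$m(s)=-\frac{L'(s)}{\mathcal L\,L(s)},\qquad D(s)=L(s)^4\exp\big(u\,m(s+i\alpha/\mathcal L)\big).$$
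Let $\mathfrak q$ be the analytic conductor at height $t$. For nearby points $s,s'$ to the right of the critical line and away from poles, the Hadamard product gives
$$\sum_\rho\operatorname{Re}\frac1{s-\rho}=\operatorname{Re}\frac{L'}L(s)+O(\log\mathfrak q),\qquad \frac{L'}L(s)-\frac{L'}L(s')=\sum_\rho\frac{s'-s}{(s-\rho)(s'-\rho)}+O(1).\tag{6}$$
For $\sigma\ge\sigma_1$ and away from poles we have $m(s)\ll\log\mathfrak q$, and so
$$D(s)\ll\mathfrak q^{O(1)}.\tag{7}$$
If $\sigma=\sigma_1$, $\log\mathfrak q\ll\mathcal L$ and $y$ is real and bounded, then (6) gives
$$\sum_\gamma\frac1{1+\mathcal L^2(t-\gamma)^2}\ll1+|m(s)|,\qquad m(s+iy/\mathcal L)\ll1+|m(s)|.\tag{8}$$

**Coefficients.** Let $a(n)$ be the Dirichlet coefficients of $D$ when $L=\zeta$. They are multiplicative, and
$$A_p(x):=\sum_ja(p^j)x^j=(1-x)^{-4}\exp\Big(\frac{\xi_px}{1-p^{-i\alpha/\mathcal L}x}\Big),\qquad \xi_p=\frac{u\,p^{-i\alpha/\mathcal L}\log p}{\mathcal L}.$$
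For a Dirichlet character, $D(s,\chi)=\sum a(n)\chi(n)n^{-s}$. For squarefree $r$ we define
$$g_r(n)=\prod_{p\mid r}g_p(n),\qquad g_p(n)=\frac p{p-1}\mathbf 1_{p\nmid n}-1 .$$

**Lemma 3.** *Let $\lambda$ be the eigenvalues of a newform or Eisenstein series of level dividing $r^2$, and let $c(d)\ll_r1$. Then*
$$\mathcal D(s):=\sum_n\frac{a(n)g_r(n)}{n^s}\sum_{d\mid r^2}c(d)\lambda(n/d)=D(s)H(s),$$
*where $H$ is holomorphic for $\sigma>\frac12$. We have $H\ll_r\mathcal L^{O(1)}$ for $\sigma\ge\sigma_1$, and $H\ll_r|\zeta(2s)|^{-6}$ for $\sigma=\sigma_1$. For $\sigma\ge\frac34$, $H$ is $O_r(1)$ and differs by $o(1)$ from its value at $u=0$.*

*Proof.* The primes dividing $r$ contribute a bounded holomorphic factor. Let $p\nmid r$ have Satake parameters $\nu^{\pm1}$, and put $x=p^{-s}$. The local factor of $D$ is $A_p(\nu x)A_p(x/\nu)$. That of $\mathcal D$ is $(\nu A_p(\nu x)-\nu^{-1}A_p(x/\nu))/(\nu-\nu^{-1})$. If $1/A_p(x)=\sum b_jx^j$, their quotient is
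$$1-\sum_{j\ge2}b_j\lambda(p^{j-2})x^j .$$
Here $b_2=6+O(|\xi_p|+|\xi_p|^2)$. Cauchy's estimate gives $b_j\ll(10/9)^jp^{O(1/\mathcal L)}$, so the terms with $j\ge3$ have a bounded sum over all $p$. Finally $\sum_p(|\xi_p|+|\xi_p|^2)p^{-2\sigma_1}\ll1$, and $\xi_p\to0$ for each $p$. All the claims follow. ∎

## 3. An Upper Bound

Fix $C>0$. For $s=\sigma_1+it$ put $\mathcal W(s)=|L(s)|^4e^{C|m(s)|}$. By (8), $D(s)\ll\mathcal W(s)$ when $C$ is large enough and $\log\mathfrak q\ll\mathcal L$. In this section constants may depend on $C$.

**Lemma 4.**

1. *If $\log\mathfrak q\ll\mathcal L$, then $\mathcal W(s)\ll T^{o(1)}$.*
2. *For a primitive character, $\int_{T/4}^{4T}\mathcal W(s)\,dt\ll T\mathcal L^4$.*
3. *For $|t|\le T$ and $\sqrt T\le K\le T$, we have $\sum_{\kappa_\pi\le K}\omega_\pi\mathcal W(s)\ll_NK^2\mathcal L^4|\zeta(2s)|^2$.*

*Proof.* We follow [So, Ha], with the extra factor $e^{C|m|}$.

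*A pointwise bound.* Let $-L'/L=\sum\Lambda_L(n)n^{-s}$. Take $x=T^\beta$ with $\mathcal L\le x\le T$. Put $s_0=\frac12+2/\log x+it$ and
$$v(n)=n^{s-s_0}\frac{\log(x/n)}{\log x}=1+O\Big(\frac{\log n}{\log x}\Big),\qquad P=\sum_{n\le x}\frac{\Lambda_L(n)v(n)}{n^s}.$$
The explicit formula [So, Lemma 1] reads
$$-\frac{L'}L(s_0)=P+\frac1{\log x}\Big(\frac{L'}L\Big)'(s_0)+\frac1{\log x}\sum_\rho\frac{x^{\rho-s_0}}{(\rho-s_0)^2}+O(1).$$
The pole of $\zeta$ is negligible in part 2, and it adds only $O(\sqrt x)$ in part 1, where we take $x=\mathcal L$.

Let $F=\sum_\rho\operatorname{Re}(s_0-\rho)^{-1}$. The second and third terms on the right total at most $\frac12(1+e^{-2})F+O(1)$. So (6) shows that $F$ and $L'/L(s_0)$ are $O(|P|+\mathcal L)$. Integrating the formula from $s_0$ to $+\infty$ gives
$$\log|L(s_0)|=\operatorname{Re}\sum_{n\le x}\frac{\Lambda_L(n)v(n)}{n^s\log n}+O\Big(\frac{|P|+\mathcal L}{\log x}\Big).$$
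The modulus of the completed $L$-function increases with $\sigma>\frac12$, so $\log|L(s)|\le\log|L(s_0)|+O(1/\beta)$. Since $|s-\rho|\ge\frac\beta2|s_0-\rho|$, (6) also gives $m(s)\ll1/\beta+|P|/\log x$. Hence
$$\log\mathcal W(s)\le4\operatorname{Re}\sum_{n\le x}\frac{\Lambda_L(n)v(n)}{n^s\log n}+O\Big(\frac1\beta+\frac{|P|}{\log x}\Big).\tag{9}$$
For $x=\mathcal L$ both sums are $O(\mathcal L^{0.61})$. This proves part 1.

*The model.* In part 2, we model the $p^{-it}$ by independent uniform points on the unit circle, and we put $N=1$. In part 3, we model the $\lambda_\pi(p)$ for $p\nmid N$ by independent Sato–Tate variables. Write $\mathbb E$ for expectation in the model.

Let $G$ be a polynomial in these variables that is non-negative for all their values. Expand it in the $(n_1/n_2)^{it}$, or in the $\lambda_\pi(n)$. Suppose that the integers involved and the sum of the absolute values of the coefficients are at most $T^{c}$, for a small absolute $c>0$. Then
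$$\frac1T\int_{T/4}^{4T}G\,dt\quad\text{or}\quad\frac1{K^2}\sum_{\kappa_\pi\le K}\omega_\pi G\qquad\text{is}\qquad\ll_N\mathbb E\,G+T^{-c}.\tag{10}$$
The first case follows by inserting a smooth majorant. The second follows from the Petersson and Kuznetsov formulas at the cusp $\infty$ and Weil's bound [IK, Ch. 14 and 16]. Old forms and Eisenstein series are included by positivity, and the off-diagonal terms for $\lambda_\pi(n)$ are $O_N(nK^{3/2})$.

For $p\nmid N$ put $Y_p=\operatorname{Re}(\Lambda_L(p)p^{-s})/\log p$. In part 3 we have $\Lambda_L(p^2)=(\lambda_\pi(p^2)-1)\log p$. Put $\Theta=1$ in part 2 and $\Theta=|\zeta(2s)|^{-2}$ in part 3. Primes dividing $N$, and cubes and higher powers of primes, contribute $O_N(1)$ to (9). Therefore
$$\log\mathcal W(s)\le4\sum_{p\le x}Y_p+\log\Theta+O_N\big(1/\beta+|V_1|+|V_2|+|V_3|\big).\tag{11}$$
Here $V_1$ collects the terms $(v(p)-1)Y_p$ and the centred prime squares. The sum $V_2+iV_3$ collects the primes and centred prime squares in $P/\log x$. In the model, each $V_i$ is a sum over $p\le x$ of independent centred terms bounded by numbers $B_p\ll p^{-1/2}\log p/\log x+1/p$. Thus
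$$\sum_p\big(B_p^2+B_pp^{-1/2}\big)\ll1.\tag{12}$$
Computing $\mathbb EY_p^2$ gives
$$\Theta\exp\Big(8\sum_p\mathbb EY_p^2\Big)\ll\mathcal L^4\quad\text{in part 2},\qquad\ll\mathcal L^4|\zeta(2s)|^2\quad\text{in part 3}.\tag{13}$$

*The decomposition.* Let $\delta>0$ be a small absolute constant. Put $\beta_j=e^j\log\mathcal L/\mathcal L$ and $x_j=T^{\beta_j}$ for $0\le j\le J$, where $J$ is maximal with $\beta_J\le\delta$. Let $S_0$ be the sum of $Y_p$ over $p\le x_0$, and $S_j$ the sum over $x_{j-1}<p\le x_j$.

Call level $j$ *good* if $S_j$, and $V_1,V_2,V_3$ for $x=x_j$, are at most $\beta_j^{-3/4}$ in modulus. Level $0$ is always good. For $j\ge1$, the variable $S_j$ also satisfies (12).

Put $\ell_j=\lceil20\beta_j^{-3/4}\rceil$ and $G_j=\big(\sum_{n\le\ell_j}(2S_j)^n/n!\big)^2$. The Taylor remainder of $e^y$ after degree $\ell$ is at most $2^{-\ell}e^{3|y|}$. So $e^{4S_j}\le(1+O(\beta_j))G_j$ at a good level, and in all cases
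$$G_j\le e^{4S_j}+3\cdot2^{-\ell_j}e^{12|S_j|}.\tag{14}$$
Apply (11) at the last level before the first bad one. With $k_j=\lfloor\delta/\beta_{j+1}\rfloor$ we obtain
$$\frac{\mathcal W}{\Theta}\ll_N\prod_{i\le J}G_i+\sum_{j<J}e^{O(1/\beta_j)}\sum_V\big(\beta_{j+1}^{3/4}V\big)^{2k_j}\prod_{i\le j}G_i ,\tag{15}$$
where $V$ runs over the four variables of level $j+1$. These polynomials have length and coefficient sum $T^{O(\delta^{1/4})}$. Hence (10) applies. Its error term is harmless, because $e^{O(1/\beta_j)}=T^{o(1)}$.

It remains to work in the model. Under the tilt $e^{4Y_p}$, the $p$-th term of $V$ has mean $O(B_pp^{-1/2})$. Use Hoeffding's lemma, (12) and (14). The last term in (14) costs a factor $1+O(\beta_i)$ in the $i$-th block. For real $y$ we find
$$\mathbb E\,e^{yV}\prod_{i\le j}G_i\ll\exp\Big(8\sum_p\mathbb EY_p^2+O(1+y^2)\Big).$$
Now use $V^{2k}\le(2k)!\,y^{-2k}(e^{yV}+e^{-yV})$ with $y=\sqrt k$. The $j$-th term of (15) has expectation at most $\exp(8\sum\mathbb EY_p^2)$ times
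$$e^{O(1/\beta_j)}\,O\big(\beta_{j+1}^{1/2}\big)^{k_j}.$$
These factors have a bounded sum over $j$. Parts 2 and 3 now follow from (13). ∎

## 4. Kloosterman Sums and the Kuznetsov Formula

We use the Kuznetsov formula for $\Gamma_0(r^2)$ at the cusps $\infty$ and $0$; see [DI, Theorem 1] and [KY]. For $n\ge1$ and $F\in C_c^\infty(0,\infty)$ it reads
$$\sum_{(c,r)=1}\frac{S(n\bar r^2,1;c)}{rc}F\Big(\frac{4\pi\sqrt n}{rc}\Big)=\sum_\pi\omega_\pi F^\sharp(\pi)\lambda^*_\pi(n)+\sum_\psi\int_{\mathbb R}\frac{F^\sharp(\eta)\,\lambda^*_{\psi,\eta}(n)}{|L(1+2i\eta,\psi^2)|^2}\,d\eta .\tag{16}$$
The notation is as follows.

- The newforms $\pi$ have level dividing $r^2$. The characters $\psi$ are primitive, of conductor dividing $r$.
- $F^\sharp=\int F(x)\mathcal J(x)\,dx/x$. Here $\mathcal J=J_{k-1}$ in weight $k$, and $\mathcal J=(J_{2i\eta}-J_{-2i\eta})/\sinh\pi\eta$ for spectral parameter $\eta$.
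- $\lambda^*(n)=\sum_{d\mid r^2}c(d)\lambda(n/d)$. The coefficients $c(d)\ll_r1$ do not depend on $n$ or $F$. In the Eisenstein case they are continuous in $\eta$.

This shape comes from grouping the spectrum into old classes. The Fricke involution is unitary and preserves each class. Each class has an orthonormal basis made of combinations of the dilates of its normalized newform, with coefficients $O_r(1)$. See [BM, Lemma 2] for cusp forms and [Yo, Section 8] for Eisenstein series.

Our test functions are
$$f(x)=x^{-1/2}e^{-ix}w(x/2T),\qquad f_z(x)=x^zf(x).$$

**Lemma 5.** *Let $0\le\operatorname{Re}z\le2$, and let $\kappa$ be the weight or the modulus of the spectral parameter. For every integer $A\ge0$,*
$$f_z^\sharp\ll_A(1+|z|)^{2A+2}\,T^{\operatorname{Re}z-1}(1+\kappa^2/T)^{-A}.$$
*For bounded $z$ and $\eta$ we have $f_z^\sharp(\eta)=c_1(2T)^{z-1}\hat w(z-1)+O(T^{\operatorname{Re}z-2})$, with $c_1$ absolute.*

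*Proof.* Put $\vartheta=x\,d/dx$. The operator $\mathcal B=\vartheta^2+x^2$ is symmetric for $dx/x$. It multiplies $\mathcal J$ by $(k-1)^2$ or by $-4\eta^2$. Moreover
$$\mathcal B(e^{-ix}g)=e^{-ix}\big(\vartheta^2g-ix(2\vartheta g+g)\big).$$
So each integration by parts gains a factor $(1+|z|)^2T/\kappa^2$.

For $x\asymp T$, the standard Bessel bounds give $\mathcal J\ll T^{-1/2}$ if $\kappa\le T^{3/4}$, and $\mathcal J\ll1$ in all cases. When $\kappa>T^{3/4}$, one more integration by parts recovers the missing $T^{-1/2}$. This proves the first claim.

For bounded $\eta$, Hankel's expansion gives $\mathcal J=2i\sqrt{2/\pi x}\,\sin(x-\frac\pi4)+O(x^{-3/2})$. This proves the second claim. ∎

For squarefree $r$ define
$$\mathcal K_r(u)=\sum_n\frac{a(n)g_r(n)}{\sqrt n}\sum_{(c,r)=1}\Psi\Big(\frac{rc}Q\Big)\frac{S(n\bar r^2,1;c)}{rc}f\Big(\frac{4\pi\sqrt n}{rc}\Big).$$

**Proposition 6.** *We have $\mathcal K_r(u)-\Phi_\alpha(u)\mathcal K_r(0)\ll_r\mathcal L^4$. The constant does not depend on $Q$.*

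*Proof.* Apply Mellin inversion to $\Psi$, then (16). With $s=(1+z)/2$ and $\mathcal D$ as in Lemma 3,
$$\mathcal K_r(u)=\frac1{2\pi i}\int_{(2)}\hat\Psi(z)\Big(\frac Q{4\pi}\Big)^z\Bigg[\sum_\pi\omega_\pi f_z^\sharp(\pi)\mathcal D_\pi(s)+\sum_\psi\int_{\mathbb R}\frac{f_z^\sharp(\eta)\mathcal D_{\psi,\eta}(s)}{|L(1+2i\eta,\psi^2)|^2}d\eta\Bigg]dz .$$
Everything converges absolutely, and $\hat\Psi$ decays faster than any power on vertical lines.

*Cusp forms.* On GRH, $\mathcal D_\pi$ is holomorphic for $\sigma>\frac12$. We move to $\operatorname{Re}z=2/\mathcal L$, where $\sigma=\sigma_1$ and $Q^z\ll1$. By (7) and Lemma 5, the ranges $\kappa_\pi>T$ and $|z|>T$ are negligible. In the remaining range, Lemmas 3 and 4 give, for $\sqrt T\le K\le T$,
$$\sum_{\kappa_\pi\le K}\omega_\pi|\mathcal D_\pi(s)|\ll_rK^2\mathcal L^4|\zeta(2s)|^{-4}\ll K^2\mathcal L^4\log^4(2+|z|).$$
Apply Lemma 5 with $A=2$ and sum over dyadic $K\ge\sqrt T$. The cusp forms contribute $O_r(\mathcal L^4)$.

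*Eisenstein series with $|\eta|>\mathcal L^{1/2}$.* In the rest of the proof, constants may depend on $r$ and $Q$. The weight $|L(1+2i\eta,\psi^2)|^{-2}$ is $O(\log^2(2+|\eta|))$. Singularities occur only for trivial $\psi$, on the line $\operatorname{Re}z=1$ and within $O(1/\mathcal L)$ of $1\pm2i\eta$.

Move the contour to $\operatorname{Re}z=1+2/\mathcal L$. Then push the part with $|\operatorname{Im}z|\le|\eta|$ to $\operatorname{Re}z=2/\mathcal L$. This crosses no singularity. By part 1 of Lemma 4, (7) and Lemma 5, the left segment contributes $T^{-1/2+o(1)}$ after integration over $\eta$. On the rest of the contour we have $|z|\ge|\eta|$ and $\mathcal D\ll(\mathcal L|z|)^{O(1)}$. The decay of $\hat\Psi$ makes this part $o(1)$.

*Eisenstein series with $|\eta|\le\mathcal L^{1/2}$.* Stay on $\operatorname{Re}z=1+2/\mathcal L$, so that $s=1+1/\mathcal L+it$. On this line $m(s)$ and $H(s)$ are bounded, and $f_z^\sharp\ll(1+|z|)^2$. Non-trivial $\psi$ contribute $O(\mathcal L)$.

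Let $\psi$ be trivial. Outside the box $|t|,|\eta|\le1$, at least one of $|t\pm\eta|$ is at least $1$. That region therefore contributes $\mathcal L^{7/2}(\log\mathcal L)^{O(1)}$. Inside the box, use the variables $z_{1,2}=\mathcal L(s-1\pm i\eta)$, which have real part $1$. As $T\to\infty$ with $z_1,z_2$ fixed,
$$\mathcal L^{-8}D(s)\to\prod_{j=1}^2z_j^{-4}e^{u/(z_j+i\alpha)},\qquad\frac{\mathcal L^2}{|\zeta(1+2i\eta)|^2}\to-(z_1-z_2)^2,\qquad f_z^\sharp(\eta)\to c_1\hat w(0)e^{z_1+z_2}.$$
The factor $\hat\Psi(z)(Q/4\pi)^zH(s)$ tends to a limit that does not depend on $z_1,z_2$ or $u$. The Jacobian is a constant times $\mathcal L^{-2}$. The rescaled integrand is dominated by the integrable function $|z_1-z_2|^2|z_1z_2|^{-4}$.

By dominated convergence and (2), the whole Eisenstein contribution is
$$\big(E\,\Phi_\alpha(u)+o(1)\big)\mathcal L^4 ,$$
where $E$ does not depend on $u$. Since $\Phi_\alpha(0)=1$, this main term cancels in $\mathcal K_r(u)-\Phi_\alpha(u)\mathcal K_r(0)$. ∎

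## 5. Proof of Theorem 2

Continue $Z_\chi(z)$ analytically, with $s=\frac12+iz$, and put $X_\chi=Z_\chi'/(\mathcal LZ_\chi)$. Let $\tau(\chi)$ be the Gauss sum. For $t\asymp T$ and $|\sigma-\frac12|\le1/\mathcal L$, the functional equation and Stirling's formula give, for either parity of $\chi$,
$$Z_\chi(z)^4=-i\frac{\tau(\bar\chi)^2}q\Big(\frac{qt}{2\pi}\Big)^{2s-1}e^{-2it}L(s,\chi)^4\big(1+O(1/T)\big),\qquad iX_\chi(z)=m(s)-\tfrac12+o(1).\tag{17}$$
Put $w_T(t)=w(t/T)/t$ and
$$E_\chi(u)=\int Z_\chi(z)^4\exp\big(iuX_\chi(z+\alpha/\mathcal L)\big)\,w_T(t)\,dt,\qquad z=t-i/\mathcal L .$$
This is an entire function of $u$.

### From integrals to sums

For squarefree $b$ coprime to $q$ let
$$\Sigma(\chi,b)=\sum_n\frac{a(n)g_b(n)\chi(n)}{\sqrt n}f\Big(\frac{4\pi\sqrt n}{bq}\Big).$$
By Mellin inversion and GRH,
$$\Sigma(\chi,b)=\frac1\pi\int_{\mathbb R}\hat f(2s-1)\Big(\frac{bq}{4\pi}\Big)^{2s-1}D(s,\chi)\prod_{p\mid b}\Big(\frac{p}{(p-1)A_p(\chi(p)p^{-s})}-1\Big)dt+o(1),$$
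where $\sigma=\sigma_1$. The error accounts for the singularities near $s=1$ when $q=1$.

Outside $T/4\le t\le4T$, integration by parts gives $\hat f(2s-1)\ll_A(T+|t|)^{-A}$, and (7) applies. Inside this range, stationary phase gives
$$\hat f(2s-1)=c_2\,t^{-1}(2t)^{2s-1}e^{-2it}\big(w(t/T)+O(1/T)\big),$$
with $c_2\neq0$ absolute. Each factor in the product over $p\mid b$ is $O(p^{-1/2})$. Part 2 of Lemma 4 and (17) now yield
$$\Sigma(\chi,b)\ll b^{-1/3}\mathcal L^4,\qquad\frac{\tau(\bar\chi)^2}q\Sigma(\chi,1)=c_3\,e^{u/2}E_\chi(u)+o(\mathcal L^4),\tag{18}$$
with $c_3\ne0$ absolute.

### Summing over characters

Put $K_q(n)=\varphi(q)^{-1}\sum^*_{\chi\bmod q}\tau(\bar\chi)^2\chi(n)$. By orthogonality, $K_p(n)=S(n,1;p)-g_p(n)$. For $j\ge2$ we have $K_{p^j}(n)=S(n,1;p^j)$, since imprimitive characters then have vanishing Gauss sums and both sides vanish when $p\mid n$. Both $K$ and $S$ are twisted multiplicative in the same way. Hence
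$$K_q(n)=\sum_{\substack{q=rc\\(r,c)=1}}\mu(r)g_r(n)S(n\bar r^2,1;c),\qquad S(n,1;c)=\sum_{\substack{c=r'd\\(r',d)=1}}\mu^2(r')g_{r'}(n)K_d(n\bar r'^2).\tag{19}$$
Write $\langle\cdot\rangle_\Psi$ for the average $\langle\cdot\rangle$ with the weight $\Psi(q/Q)$ in place of the condition $Q\le q\le2Q$. By (18) and the first identity in (19),
$$c_3\,e^{u/2}\langle E_\chi(u)\rangle_\Psi=\sum_r\mu(r)\mathcal K_r(u)+o(\mathcal L^4).$$

To bound the large $r$, insert the second identity of (19) in $\mathcal K_r$ and put $b=rr'$. There are at most $3Q/b$ moduli $d$. Each contributes at most $O(b^{-1}\max_\chi|\Sigma(\chi,b)|)$, because $|\tau(\bar\chi)|^2=d$. So (18) gives
$$\sum_{r>R}\mu^2(r)|\mathcal K_r(u)|\ll Q\mathcal L^4\sum_{b>R}b^{-7/3}\sum_{r\mid b}1\ll Q\mathcal L^4/R .$$
For $r\le R$ we apply Proposition 6. The result is
$$\langle E_\chi(u)\rangle_\Psi-e^{-u/2}\Phi_\alpha(u)\langle E_\chi(0)\rangle_\Psi\ll\big(O_R(1)+Q/R\big)\mathcal L^4 .\tag{20}$$

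### Returning to the critical line

For a function $G$ put $I(y)=\int G(t-iy)w_T(t)\,dt$, so that $I'(y)=i\int G(t-iy)w_T'(t)\,dt$. We use three choices:
$$Z^4e^{iuX}\ \ (0\le u\le U),\qquad Z^4X^5=\mathcal L^{-4}Z'^4X,\qquad Z(z)^4X(z+\alpha/\mathcal L).$$
Let $0<y\le1/\mathcal L$. Then $Z,Z'\ll T^{o(1)}$ and $\int_{T/4}^{4T}|X(t-iy)|\,dt\ll T\log(1/y)$. Also $e^{iuX}\ll1$, because $\operatorname{Re}m\le O(1)$ by (6). In all three cases it follows that
$$I(0^+)=I(1/\mathcal L)+o(1).\tag{21}$$

In particular, $E_\chi(0)=\int Z^4w_T\,dt+o(1)$. If $\Psi$ and $w$ are not identically zero, (1) then shows that $\langle E_\chi(0)\rangle_\Psi\gg Q\mathcal L^4$ for large $Q$. In (20), let $T\to\infty$, then $Q\to\infty$, then $R\to\infty$. We obtain, uniformly for $|u|\le U$,
$$\frac{\langle E_\chi(u)\rangle_\Psi}{\langle E_\chi(0)\rangle_\Psi}\rightsquigarrow e^{-u/2}\Phi_\alpha(u).\tag{22}$$
By Cauchy's formula, the derivatives at $u=0$ converge as well.

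We now prove (3)–(5) with the smooth weights $\Psi$ and $w_T$. All summands and integrands are non-negative, so the sharp cutoffs follow by choosing majorants and minorants and using (1).

### The discrete moments

The last two choices of $G$ are real on the real axis and have simple poles there. So $\operatorname{Im}I(0^+)$ is $\pi$ times the weighted sum of the residues. With (21), this gives
$$\sum_\gamma Z'(\gamma)^4w_T(\gamma)=-\frac{\mathcal L^5}\pi\big(\operatorname{Re}E_\chi^{(5)}(0)+o(1)\big)\qquad(\alpha=0),$$
$$\sum_\gamma\big(Z^4w_T\big)(\gamma-\alpha/\mathcal L)=-\frac{\mathcal L}\pi\big(\operatorname{Re}E_\chi'(0)+o(1)\big).$$
By Lemma 1,
$$e^{-u/2}\Phi_0(u)=1-\frac{u^2}{120}+\frac{u^4}{13440}-\frac{u^5}{172800}+\cdots.\tag{23}$$
Its fifth derivative at $0$ is $-1/1440$. As $|Z'(\gamma)|=|L'(\rho,\chi)|$, this proves (3).

The first derivative of $e^{-u/2}\Phi_\alpha(u)$ at $0$ is $\Phi_\alpha'(0)-\frac12$. Its real part is even in $\alpha$, so Lemma 1 gives (4).

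### The joint moments

Take $\alpha=0$. Consider the law of $X_\chi(t)$ under the probability measure proportional to $\Psi(q/Q)\varphi(q)^{-1}Z_\chi(t)^4w_T(t)\,dt$. It suffices to argue along sequences $Q_n\to\infty$, with $T_n\to\infty$ as fast as we please.

By (21), (22) and complex conjugation, the characteristic function of this law tends to $e^{-|u|/2}\Phi_0(|u|)$ for all real $u$. By Lévy's theorem the laws converge. Fourier inversion shows that twice the limiting variable has density
$$\frac1\pi\operatorname{Re}\Big[\frac1{1-ix}\,{}_2F_2\Big(\tfrac52,1;5,4;\frac8{1-ix}\Big)\Big].$$
This is the density of the variable $\mathbf X(2)$ of [ABGS], where $\mathbb E|\mathbf X(2)/2|^{2h}$ is shown to equal the right side of (5).

To pass to moments, it is enough to prove for every $0\le h<\frac52$ that
$$\int Z^4|X|^{2h}w_T\,dt\ll_h\mathcal L^4,\tag{24}$$
since (24) for a slightly larger $h$ gives uniform integrability.

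Put $s=\sigma_1+it$, $M(t)=1+|m(s)|$ and $\Delta(t)=\min(1,\mathcal L\min_\gamma|t-\gamma|)$. The Hadamard product and (8) give
$$|Z(t)|\ll\Delta(t)|L(s)|,\qquad|X(t)|\ll M(t)/\Delta(t).$$
Consider an interval of length $1/\mathcal L$. By (8), $M$ varies on it by a bounded factor, $\log|L(s)|$ varies by $O(M)$, and there are $O(M)$ zeros within $1/\mathcal L$ of it. Since $4-2h>-1$, the integral of $\Delta^{4-2h}$ over the interval is $O_h(M/\mathcal L)$.

So the integral of $Z^4|X|^{2h}$ over the interval is bounded by a constant times that of $\mathcal W(s)$, for a suitable $C$. Part 2 of Lemma 4 gives (24). This proves (5), and completes the proof of Theorem 2. ∎

## 6. Properties of the Constants

Following [De], let $h_\mu$ be the product of the hook lengths of a partition $\mu$, and put $k\uparrow\mu=\prod_{(i,j)\in\mu}(k+j-i)$.

**Proposition 7.** *We have*
$$\Phi_0(u)=\sum_{l(\mu)\le2}\frac{u^{|\mu|}}{h_\mu^2}\,\frac{2\uparrow\mu}{4\uparrow\mu}.$$

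*Proof.* Let $B(u)=\sum_ju^j/(j!(j+2)!)$, so that $uB''+3B'=B$. The proof of Lemma 1 shows that $\Phi_0=12(B^2-2BB'-uB'^2)$. For $i>j\ge0$, the partition $(i-1,j)$ contributes
$$\frac{12\,(i-j)^2\,u^{i+j-1}}{i!\,(i+2)!\,j!\,(j+2)!}.$$
These terms sum to $12(BB'+uBB''-uB'^2)$. By the differential equation, this is $\Phi_0$. ∎

**Remarks.**

- For $r\le4$, the coefficient of $u^r/r!$ is the sum over partitions in [De, Theorem 2] at $k=2$. The constant in (3) comes from $r=5$, the first value beyond the range $r\le2k$ of that theorem.
- At $h=1$ and $h=2$, (5) gives $1/60$ and $1/560$, as (23) also shows. These are Conrey's values for $\zeta$.
- On GRH, $Z$ has exactly one extremum between consecutive distinct large zeros. The sum of $Z^4$ over the extrema in $[T,2T]$ is therefore $2\mathcal V_\chi(\frac12)+O(T^\varepsilon)$, and (5) evaluates it on average.
- The right side of (4) is $\alpha^4/(1440\pi)+O(\alpha^6)$, in agreement with (3).
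- Put $\kappa_\chi(T)=1440\pi\,\mathcal M'_\chi/(\mathcal L^5I_q)$. For every $\varepsilon>0$, the pigeonhole principle gives fixed characters $\chi_1,\chi_2$ with $\limsup\kappa_{\chi_1}\ge1-\varepsilon$ and $\liminf\kappa_{\chi_2}\le1+\varepsilon$. So if $\kappa_\chi(T)$ has a limit that does not depend on $\chi$, that limit is $1$.

## 7. Further Work

The case $Q=1$ remains open. Our bound for the cusp forms then has the same order as the main term. What is needed is cancellation in sums $\sum_{n\le x}a(n)e(2\sqrt n)$ beyond the scale $x^{3/4}$ that RH supplies, and this is close to Hypothesis S of Iwaniec, Luo and Sarnak [ILS].

The method should also give the second discrete moment for a bounded set of twists of a fixed cusp form. We have not carried this out.
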